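\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\Pol}{\Delta}
\newcommand{\Int}{\mathring{\Delta}}
\newcommand{\bd}{\partial\Delta}
\newcommand{\Ll}{{\mathbf L}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\ip}[1]{\langle #1\rangle}
\begin{document}

\title[Simple creases and extremal toric surfaces]
{Simple creases, K-stability of polygons,\\ and extremal toric surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a labelled polygon is uniformly K-stable as soon as its relative
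Donaldson--Futaki functional is positive on convex functions with a single
crease. No sign condition is imposed on the extremal affine function. This
proves the extremal case of Donaldson's conjecture, with real piecewise linear
test functions, for all smooth toric surfaces, and reduces the existence of an
extremal metric to the positivity of finitely many explicit polynomials in two
variables. The crease criterion also holds for the $(w,p)$-extremal metrics of
Apostolov, Calderbank, Gauduchon and Legendre when $p\geq4$ or $p\leq-1$.
\end{abstract}

\maketitle

\section*{Introduction}

Explicit constructions have supplied much of what is known about extremal
K\"ahler metrics on toric varieties. The Levi--K\"ahler reduction of Apostolov,
Calderbank, Gauduchon and Legendre~\cite{ACGL} is one of them. It produces a
toric metric from any labelled $m$-dimensional polytope which is
combinatorially a product of simplices. For a projective cube this metric is
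\emph{$(w,p)$-extremal}, with $p=m+2$ and a particular affine weight $w$. When
$m=2$, however, the construction stops at quadrilaterals, as do the ambitoric
methods of~\cite{ACG,Legendre}. For a polygon with more edges one no longer
expects a formula for the metric, but one may still hope to decide from the
polygon whether the metric exists.

Donaldson~\cite{D1} proposed how this should be done. A labelled polytope
$(\Pol,\Ll)$ determines a linear functional
\[
\cF(f)=2\int_{\bd}f\,d\sigma-\int_\Pol fA\,d\mu,
\]
where the \emph{extremal affine function} $A$ is fixed by requiring $\cF$ to
vanish on affine functions. His conjecture, in the form stated in~\cite{ACG},
is that an extremal metric exists if and only if $\cF(f)>0$ for every piecewise
linear convex function $f$ which is not affine. He proved this for polygons
with $A$ constant~\cite{D1,D2}. Along the way he found that borderline cases
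are detected by \emph{simple} functions $\max(0,\ell)$, with $\ell$ affine,
which have just one crease.

That discovery rests on a sign (see also~\cite{Sz}). Where $A>0$, raising $f$
lowers $\cF(f)$, so a minimizer is the convex envelope of its boundary values.
Wang and Zhou~\cite{WZ} developed this into a criterion for polygons with
$A\geq0$, and Futaki and Ono~\cite{FO} adapted it to the Einstein--Maxwell
setting. But $A$ already changes sign for some K\"ahler classes on Hirzebruch
surfaces. Where $A<0$ it pays to \emph{lower} $f$, which seems to favour
functions whose creases meet inside $\Pol$. Quadrilaterals were settled
in~\cite{ACG} by solving the equation explicitly, and the general extremal case
was recorded there as open. The crease criterion is sometimes quoted without a
sign hypothesis (for instance in~\cite{DM}), but we know of no proof in the
literature for general polygons on which $A$ changes sign.

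In the meantime the analysis has been completed. On a smooth toric variety, an
extremal metric exists if and only if $\cF$ is \emph{uniformly}
positive~\cite{CC,CLS,He,LLS}, and the same is now known with
weights~\cite{Jubert,JP}. The remaining issue is thus the passage from
piecewise linear functions to uniform stability. It is not a formality: outside
toric geometry, K-polystability does not imply existence~\cite{Liu}, and even on
a semistable polygon $\cF$ can vanish on smooth nonaffine convex
functions~\cite{TZ}.

We carry out this passage for all polygons. Theorem~\ref{t:crease} states that
$\cF$ is nonnegative on all convex functions if it is nonnegative on simple
ones, and uniformly positive if it is positive on simple ones. The labels and
the sign of $A$ are arbitrary, and the result holds for the $(w,p)$-weighted
functional whenever $p\geq4$ or $p\leq-1$. For smooth toric surfaces we deduce
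in Theorem~\ref{t:existence} that a (weighted) extremal metric exists exactly
when $\cF$ is positive on simple functions. In the unweighted case this is a
condition on one polynomial of bidegree at most $(3,3)$ for each pair of edges.
In particular, the extremal classes of a toric surface form a semialgebraic
set, and membership is decidable (Corollary~\ref{c:poly}).

The reason why creases cannot meet is easiest to see without weights. Suppose
that $\cF\geq0$ on convex functions and $\cF(f)=0$, and regard $A$ as a height.
Each region on which $f$ is affine must balance its own share of the boundary
measure. This forces a region containing a point of height $-d$ to rise at
least to height $+d$. On the other hand, if two such regions separate at height
$-d$ and both rise above $+d$, then the wedge between them is destabilizing.
The two thresholds coincide. With suitable weights, the horizontal line at
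height $d$ is replaced by a strictly convex curve, and the coincidence becomes
a strict incompatibility. We therefore treat such weights first, and obtain the
unweighted case as a limit.

Section~\ref{s:pre} contains the definitions, a compactness statement due to
Donaldson, and the convexity of the threshold curve. The geometry is in
Section~\ref{s:null}, where we localize $\cF$ using Strassen's
theorem~\cite{Strassen}. This kind of localization is familiar from martingale
transport and from the sweeping conditions of Rochet and Chon\'e~\cite{RC}, and
one of our estimates is an elementary instance of measure contraction along
transport rays. The main theorems follow in Section~\ref{s:main}.

Our stability results cover toric orbifolds, but we deduce existence only for
smooth surfaces, since that is the setting of the analytic theorems we quote.
As in~\cite{ACG}, creases are allowed to be irrational throughout.

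\section{Weighted K-stability of labelled polygons}\label{s:pre}

\subsection{Labelled polygons and $(w,p)$-extremality}

Let $\Pol=\{z\in\R^2\mid L_j(z)\geq0\text{ for all }j\}$ be a compact convex
polygon with interior $\Int$, labelled by one affine function $L_j$ for each
edge. Let $d\mu$ be Lebesgue measure, and let $d\sigma$ be the measure on $\bd$
given on the $j$th edge by $dL_j\wedge d\sigma=-d\mu$. Fix $p\in\R$ and an
affine function $w$ which is positive on $\Pol$. There is a unique affine
function $A$ such that
\begin{equation}\label{eq:F}
\cF_{w,p}(f)=2\int_{\bd}f\,w^{1-p}\,d\sigma-\int_\Pol fA\,w^{-1-p}\,d\mu
\end{equation}
vanishes whenever $f$ is affine.

If $(\Pol,\Ll)$ is the labelled polygon of a toric orbifold, a toric metric is
described in momentum coordinates by the matrix $\bH$ of inner products of the
generators of the torus. The weighted scalar curvature of~\cite{ACGL,AM} is
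then
\begin{equation}\label{eq:scal}
s_{J,w,p}=-w^{p+1}\sum_{i,j}\bigl(w^{1-p}\bH_{ij}\bigr)_{,ij}.
\end{equation}
The metric is \emph{$(w,p)$-extremal} if this is affine, in which case it
equals $A$. For $w=1$ the value of $p$ is irrelevant, and we recover Calabi's
extremal metrics.

Unless stated otherwise, convex functions on $\Pol$ are continuous. A convex
function $f$ is \emph{normalized} at $z_0\in\Int$ if $f\geq f(z_0)=0$. This can
always be arranged by adding an affine function.

\begin{defn}
A function on $\Pol$ is \emph{simple} if it equals $\max(0,\ell)$ for a
nonconstant affine function $\ell$ vanishing somewhere in $\Int$. We say that
$(\Pol,\Ll,w,p)$ is
\begin{itemize}
\item \emph{K-semistable} if $\cF_{w,p}(f)\geq0$ for all convex $f$;
\item \emph{K-polystable} if $\cF_{w,p}(f)>0$ for all nonaffine piecewise
linear convex $f$ (with real coefficients);
\item \emph{uniformly K-stable} if there is $c>0$ such that
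$\cF_{w,p}(f)\geq c\int_{\bd}f\,d\sigma$ for all convex $f$ normalized at
$z_0$.
\end{itemize}
\end{defn}
The last condition does not depend on the choice of $z_0$; see
e.g.~\cite{DJ}.

\subsection{Admissible functionals}

We shall need to deform $\cF_{w,p}$, so we work in a slightly larger class. Let
$d\tau$ denote arc length on $\bd$.

\begin{defn}
An \emph{admissible functional} is one of the form
\[
\cF(f)=\int_{\bd}f\beta\,d\tau-\int_\Pol fa\,d\mu,\qquad a=Aw^{-k},
\]
which vanishes on affine functions. Here $\beta$ is measurable and lies between
two positive constants, $A$ and $w$ are affine, $w>0$ on $\Pol$, and $k\geq5$
or $k\leq0$. We call $\cF$ \emph{generic} if $k>5$ or $k<0$, and $1,w,A$ are
linearly independent.
\end{defn}

Thus $\cF_{w,p}$ is admissible, with $k=p+1$, if $p\geq4$ or $p\leq-1$. It is
also admissible if $w$ is constant.

Given $w$ and $k$, put $v=w^{1-k}$. We normalize convex functions at the
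barycentre $z_0$ of $v\,d\mu$, and for normalized $f$ we write
$\|f\|=\int_{\bd}f\,d\tau$. Let $\Pol_r=z_0+r(\Pol-z_0)$. Since
$f(z_0+s(t-z_0))\leq sf(t)$ for $t\in\bd$ and $0\leq s\leq1$, there is a
constant $C$ with
\begin{equation}\label{eq:collar}
\int_{\Pol\setminus\Pol_r}f\,d\mu\leq C(1-r)\|f\|\qquad(0\leq r<1).
\end{equation}
In particular $|\cF(f)|\leq C'\|f\|$ for any admissible $\cF$ and some constant
$C'$. The next lemma is a weighted form of a device of Donaldson and
Zhou--Zhu~\cite{D1,ZZ}.

\begin{lemma}\label{l:ref}
The functional $\cF_0(f)=\int_\Pol\ip{z-z_0,df}\,v\,d\mu$ is admissible, with
the same $w$ and $k$, and its affine function $A_0$ is a linear combination of
$1$ and $w$. There is $c_0>0$ such that $\cF_0(f)\geq c_0\|f\|$ for all
normalized convex $f$.
\end{lemma}
\begin{proof}
By the choice of $z_0$, $\cF_0$ vanishes on affine functions. The divergence
theorem puts it in the required form, with $\beta_0=v\,\ip{z-z_0,n}$, where $n$
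is the outward unit normal, and
\[
a_0=\operatorname{div}\bigl(v\,(z-z_0)\bigr)
=\bigl((3-k)w+(k-1)w(z_0)\bigr)w^{-k}.
\]
If $f$ is normalized then $\ip{z-z_0,df}\geq f\geq0$, so
$\cF_0(f)\geq\int_\Pol fv\,d\mu$. Hence
$\int_{\bd}f\beta_0\,d\tau=\cF_0(f)+\int_\Pol fa_0\,d\mu$ is at most a fixed
multiple of $\cF_0(f)$.
\end{proof}

\begin{defn}
Let $\cF$ be admissible and nonnegative on convex functions. A \emph{null
function} for $\cF$ is a lower semicontinuous convex function
$f\colon\Pol\to[0,\infty]$ which is integrable on $\Pol$ and on $\bd$, is not
affine on $\Int$, and satisfies $\cF(f)=0$.
\end{defn}

We recall the compactness argument of~\cite[\S5.2]{D1}.

\begin{lemma}\label{l:compact}
Let $\cF$ be admissible and nonnegative on convex functions. If there are
normalized convex functions $f_n$ with $\|f_n\|=1$ and $\cF(f_n)\to0$, then
$\cF$ has a null function.
\end{lemma}
\begin{proof}
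By~\eqref{eq:collar}, the $f_n$ are bounded in $L^1$, so a subsequence converges
locally uniformly on $\Int$ to a convex function $f\geq f(z_0)=0$.
By~\eqref{eq:collar} again, it also converges in $L^1$. Extend $f$ to $\bd$ by
taking limits along rays from $z_0$; this is its lower semicontinuous
extension. Each $f_n$ is nondecreasing along these rays, so
$f\leq\liminf f_n$ on $\bd$. Fatou's lemma shows that $f$ is integrable on
$\bd$ and that $\cF(f)\leq0$.

The continuous convex functions $f(z_0+r(z-z_0))$ increase to $f$ as $r\to1$,
so $\cF(f)\geq0$. Finally, if $f$ were affine on $\Int$ it would vanish, and
then $\liminf\cF(f_n)\geq\inf\beta>0$.
\end{proof}

\subsection{Long segments}

Let $\cF$ be a generic functional. For $u,t\in\Pol$ we set
\begin{equation}\label{eq:Phi}
\Phi(u,t)=\int_0^1s(1-s)\,a\bigl(u+s(t-u)\bigr)\,ds.
\end{equation}

\begin{defn}
If $A(u)<0$, the segment $[u,t]$ is \emph{long} when $\Phi(u,t)\geq0$.
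\end{defn}

A long segment has $A(t)>0$. More precisely, for $r>0$ let $q=1-s+sr$ and
\[
m_0(r)=\int_0^1s(1-s)^2q^{-k}\,ds,\quad
m_1(r)=\int_0^1s^2(1-s)\,q^{-k}\,ds,\quad\kappa=\frac{m_0}{m_1}.
\]
Since $A$ and $w$ are affine, $\Phi(u,t)$ is a positive multiple of
\begin{equation}\label{eq:threshold}
A(t)-|A(u)|\,\kappa\bigl(w(t)/w(u)\bigr).
\end{equation}

\begin{lemma}\label{l:kappa}
If $k>5$ or $k<0$, then $\kappa''>0$ on $(0,\infty)$.
\end{lemma}
\begin{proof}
The substitution $\tilde s=sr/q$ gives $\kappa_k(r)=r\,\kappa_{5-k}(1/r)$,
hence $\kappa_k''(r)=r^{-3}\kappa_{5-k}''(1/r)$. We may therefore assume $k>5$.
Put $b=(k-3)/2$, so that $b>k/5>1$.

First, $\kappa'>0$. Indeed, $1/(1+\kappa)$ is the mean of $s$ for the density
proportional to $s(1-s)q^{-k}$. Its $r$-derivative is the covariance of $s$
with $\partial_r\log q^{-k}=-ks/q$, which is strictly decreasing in $s$.

Differentiating under the integral gives $m_0'+rm_1'=-km_1$, and an integration
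by parts gives $(r-1)m_0'=2(m_1-m_0)$. Thus $\kappa$ satisfies the Riccati
equation
\begin{equation}\label{eq:ric}
r(r-1)\kappa'=2r-2\kappa^2+(k-2)(r-1)\kappa.
\end{equation}
Differentiating twice, we obtain
\begin{equation}\label{eq:ric2}
r(r-1)\kappa'''+\bigl(4r-2+4\kappa-(k-2)(r-1)\bigr)\kappa''
=4\kappa'(b-\kappa').
\end{equation}
Since $\kappa(1)=1$, the first derivative of~\eqref{eq:ric} gives
$\kappa'(1)=k/5$, and then~\eqref{eq:ric2} gives $\kappa''(1)=k(k-5)/25>0$.

We next show that $\kappa'<b$ on $[1,\infty)$. In terms of
$T=\kappa-b(r-1)$, equation~\eqref{eq:ric} reads
\begin{equation}\label{eq:T}
r(r-1)T'=2(1-T^2)+(r-1)\bigl(2-b-(2b-1)T\bigr),
\end{equation}
with $T(1)=1$ and $T'(1)<0$. At a point $r>1$ where $T=-1$ we would have
$T'=(1+b)/r>0$, so $T>-1$ on $[1,\infty)$. Suppose $T'$ has a first zero
$r_1>1$. Then $T''(r_1)\geq0$ and $|T(r_1)|<1$, and~\eqref{eq:T} gives
$2-b-(2b-1)T(r_1)<0$. But differentiating~\eqref{eq:T} shows that this last
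quantity equals $r_1(r_1-1)T''(r_1)$, a contradiction.

Now suppose that $\kappa''$ has a zero, and let $r_0$ be one nearest to $1$.
Then $(r_0-1)\kappa'''(r_0)\leq0$. Also $0<\kappa'(r_0)<b$: for $r_0>1$ this has
just been proved, and for $r_0<1$ it follows from $\kappa'(r_0)<\kappa'(1)$.
These inequalities contradict~\eqref{eq:ric2}.
\end{proof}

Since $(w,A)$ are affine coordinates on the plane, Lemma~\ref{l:kappa}
and~\eqref{eq:threshold} have the following consequence.

\begin{prop}\label{p:long}
If $[u,t]$ and $[u,t']$ are long and $t\neq t'$, then $\Phi(u,t'')>0$ for every
$t''$ in the open segment $(t,t')$.
\end{prop}

\section{The geometry of null functions}\label{s:null}

Throughout this section, $\cF$ is a generic functional which is nonnegative on
convex functions, and $f$ is a null function for $\cF$. We use $(w,A)$ as
euclidean coordinates, scaled if necessary so that the factor between
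$d\mu$ and $dw\,dA$ can be ignored. We write $y=A$ and call it the
\emph{height}; lines of constant height are \emph{horizontal}.

\subsection{Contact sets and localization}

A \emph{contact set} is a nonempty set of the form
$\{z\in\Pol\mid f(z)=\ell(z)\}$, where $\ell\leq f$ is affine. Contact sets are
compact and convex. A segment (possibly a point) is \emph{flat} if it lies in a
contact set. We shall often use two elementary facts.
\begin{itemize}
\item[(F1)] A contact set containing a point of the relative interior of a flat
segment contains the whole segment. Indeed, $f-\ell$ is affine and nonnegative
on that segment.
\item[(F2)] If $[u_n,t_n]$ is flat, $u_n\to u\in\Int$ and $t_n\to t$, then
$[u,t]$ is flat. Indeed, the corresponding affine functions $\ell_n$ support $f$
at $u_n$, so a subsequence converges to some $\ell\leq f$. By lower
semicontinuity, limits of points of $\{f=\ell_n\}$ lie in $\{f=\ell\}$.
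\end{itemize}

\begin{defn}
A point of $\Int$ is an \emph{apex} of $f$ if it is not in the relative
interior of any flat segment of positive length.
\end{defn}

By (F1), an extreme point of a contact set either lies on $\bd$ or is an apex.

Let $D\sub\Int$ be the Borel set of full measure on which $f$ is
differentiable. Each $u\in D$ lies in exactly one contact set $C_u$. The map
$u\mapsto C_u$ is upper semicontinuous, hence Borel for the Hausdorff metric on
compact sets.

Write $a=a_+-a_-$ with $a_\pm=\max(\pm a,0)$, and set
\[
\nu_0=a_+\,d\mu,\qquad\nu_1=\beta\,d\tau+a_-\,d\mu.
\]
These measures have the same mass, and $\int g\,d\nu_0\leq\int g\,d\nu_1$ for
all convex $g$. Strassen's theorem~\cite{Strassen} states that there is then a
measurable family of probability measures $\pi_u$ on $\Pol$, with $\pi_u$ having
barycentre $u$ for $\nu_0$-almost every $u$, such that
$\nu_1=\int\pi_u\,d\nu_0(u)$. As $\cF(f)=0$, Jensen's inequality
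$f(u)\leq\int f\,d\pi_u$ is an equality for $\nu_0$-almost every $u$. Therefore
\begin{equation}\label{eq:support}
\pi_u(C_u)=1\qquad\text{for $\nu_0$-almost every }u.
\end{equation}

\begin{lemma}\label{l:local}
Let $\cC$ be a Borel family of compact sets and $U=\{u\in D\mid C_u\in\cC\}$.
Let $\psi$ be a convex function on the plane such that $\psi\leq0$ on
$C_u\cap\bd$ for all $u\in U$. Then $\int_U\psi a\,d\mu\leq0$.
\end{lemma}
\begin{proof}
Since $\nu_1(\Int\setminus D)=0$, almost every $\pi_u$ is carried by
$C_u\cap(D\cup\bd)$. If $t\in C_u\cap D$ then $C_t=C_u$, so $t\in U$ if and only
if $u\in U$. Hence, for $\nu_0$-almost every $u\in U$,
\[
\psi(u)\leq\int\psi\,d\pi_u\leq\int_U\psi\,d\pi_u,
\]
while $\pi_u(U)=0$ for $\nu_0$-almost every $u\notin U$. Integrating with
respect to $\nu_0$ gives $\int_U\psi a_+\,d\mu\leq\int_U\psi a_-\,d\mu$.
\end{proof}

The next lemma is a version of Donaldson's observation about the region $A>0$.

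\begin{lemma}\label{l:positive}
No apex has positive height. Consequently, a contact set which reaches a
positive height has a highest point on $\bd$.
\end{lemma}
\begin{proof}
The measure $\nu_1$ is carried by the compact set
$Z=\bd\cup(\Pol\cap\{y\leq0\})$. By~\eqref{eq:support} and Carath\'eodory's
theorem, almost every $u\in\Int$ of positive height is a convex combination of
three points of $C_u\cap Z$. Passing to the limit as in (F2), every $z\in\Int$
of positive height is a convex combination of points of $C\cap Z$ for some
contact set $C$. Since $z\notin Z$, it is not an extreme point of $C$, so it is
not an apex. For the last statement, choose a highest point which is also an
extreme point.
\end{proof}

\subsection{Long flat segments}

For $u\in\Int$ of negative height, let
\[
\Gamma(u)=\{t\in\Pol\mid[u,t]\text{ is long and flat}\}.
\]
We show that this set is nonempty and convex.

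\begin{prop}\label{p:nonempty}
$\Gamma(u)$ is nonempty.
\end{prop}
\begin{proof}
Suppose not. By (F2) and the continuity of $\Phi$, there is an open disc
$N\sub\Int\cap\{y<0\}$ about $u$ such that
\begin{equation}\label{eq:short}
\Phi(o,t)<0\quad\text{whenever $o\in N$ and $[o,t]$ is flat.}
\end{equation}

\emph{Two-dimensional contact sets.} Suppose that a contact set $C$ with
nonempty interior meets $N$. Choose $o\in N$ in the interior of $C$. Let $\psi$
be the convex function with $\psi(o+s(t-o))=s-1$ for $t\in\partial C$ and
$s\geq0$. In the coordinates $(s,t)$ we have $d\mu=s\,ds\,d\omega(t)$ for a
positive measure $\omega$ on $\partial C$. Thus
\[
\int_C\psi a\,d\mu=-\int_{\partial C}\Phi(o,t)\,d\omega(t)>0.
\]
This contradicts Lemma~\ref{l:local} for $\cC=\{C\}$. So $C_z$ is a point or a
segment for every $z\in D\cap N$.

\emph{Choice of a segment.} Apply Lemma~\ref{l:local} to the family of compact
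subsets of $\{y\leq0\}$, with $\psi=-1$. It shows that $C_z$ reaches a positive
height for almost every $z\in N$. Also, for almost every $z\in N$, the set
$C_z$ lies in the support of the image of $\mu|_{D\cap N}$ under
$z\mapsto C_z$, because the space of compact sets is separable. Fix $z$ with
both properties and put $S=C_z$.

Let $t_S$ be the top of the segment $S$, at height $h>0$. Choose $o\in S\cap N$
strictly higher than $z$, at height $y_0<0$. For small $\eps>0$, let $\cC$ be
the family of segments at Hausdorff distance less than $\eps$ from $S$, and let
$U$ be as in Lemma~\ref{l:local}. Then $\mu(U)>0$. Every segment of $\cC$
descends below height $y_0$ and stays below height $h_\eps=h+\eps$. Taking
$\psi=y-h_\eps$ in Lemma~\ref{l:local}, we get
\begin{equation}\label{eq:balance}
\int_U(h_\eps-y)\,a\,d\mu\geq0.
\end{equation}
We show that this integral is in fact negative.

\emph{Widths.} Let $\hat U=\Int\cap\bigcup_{z'\in U}C_{z'}$, so that
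$\hat U\cap D=U$. Let $W(y)$ be the outer measure of the horizontal slice of
$\hat U$ at height $y$. For almost every $y$ this is the measure of the slice of
$U$. We claim that
\begin{equation}\label{eq:width}
Q(y)=W(y)/(y-y_0)\quad\text{is nonincreasing for }y>y_0.
\end{equation}

Let $y_0<y'<y$ and $\theta=(y'-y_0)/(y-y_0)$. For each $t\in\hat U$ at height
$y$, choose a segment $C_{z'}$ through $t$ with $z'\in U$, and let $o(t)$ be its
point at height $y_0$. If $t$ is to the left of $t'$, then $o(t)$ is not to the
right of $o(t')$. Otherwise $[o(t),t]$ and $[o(t'),t']$ would cross
transversally, and by (F1) both would lie in the segment $C_{z'}$.

It follows that the map $t\mapsto\theta t+(1-\theta)o(t)$ multiplies distances
by at least $\theta$. It takes values in the slice of $\hat U$ at height $y'$.
Hence $W(y')\geq\theta\,W(y)$, which is~\eqref{eq:width}.

\emph{The estimate.} Let $\rho(y)$ be the value of $w^{-k}$ at the point of
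height $y$ on the line containing $S$. On $U\cap\{y\geq y_0\}$ we have
$a\leq(y+\eta|y|)\rho(y)$, where $\eta\to0$ as $\eps\to0$. Put
\[
G(y)=(h_\eps-y)(y-y_0)(y+\eta|y|)\rho(y).
\]
As $\eps\to0$, the integral $\int_{y_0}^{h_\eps}G\,dy$ tends to
$(h-y_0)^3\,\Phi(o,t_S)$, which is negative by~\eqref{eq:short}. Take $\eps$ so
small that the integral is negative and $\eta<1$. Then $G<0$ on $(y_0,0)$ and
$G>0$ on $(0,h_\eps)$, so~\eqref{eq:width} gives
\[
\int_{U\cap\{y>y_0\}}(h_\eps-y)\,a\,d\mu\leq\int_{y_0}^{h_\eps}GQ\,dy
\leq Q(0)\int_{y_0}^{h_\eps}G\,dy\leq0.
\]
Equality throughout would force $Q(0)=0$, and then $Q=0$ almost everywhere,
so that $U\cap\{y>y_0\}$ would have measure zero. On $U\cap\{y\leq y_0\}$ the
integrand $(h_\eps-y)a$ is strictly negative. Since $\mu(U)>0$, this
contradicts~\eqref{eq:balance}.
\end{proof}

\begin{prop}\label{p:convex}
$\Gamma(u)$ is convex.
\end{prop}
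\begin{proof}
Let $t,t'\in\Gamma(u)$ be distinct, and let $C\supseteq[u,t]$ and
$C'\supseteq[u,t']$ be contact sets. By Proposition~\ref{p:long}, it suffices to
prove that the triangle $T$ with vertices $u,t,t'$ lies in $C\cup C'$. If these
points are collinear, then one segment contains the other and there is nothing
to prove. Otherwise let $\lambda$ be the affine function with $\lambda(u)=1$
and $\lambda(t)=\lambda(t')=0$, and put $E=T\setminus(C\cup C')$.

Let $\cC$ be the family of compact subsets of $T\cup\{\lambda\leq0\}$ other
than $C$ and $C'$, and let $U$ be as in Lemma~\ref{l:local}. Clearly
$U\cap\{\lambda>0\}\sub E$.

Conversely, let $z\in D\cap E$ lie in the interior of $T$. Suppose that $C_z$
contains a point $z'\notin T$ with $\lambda(z')>0$. Then the open segment
$(z,z')$ meets $[u,t]\cup[u,t']$, and (F1) gives $z\in C\cup C'$, which is
false. Hence $z\in U$. Thus $U\cap\{\lambda>0\}$ and $E$ agree up to a set of
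measure zero.

Since $u\in\Int$, we have $T\cap\{\lambda>0\}\sub\Int$. So
Lemma~\ref{l:local} applies to $\psi=\max(0,\lambda)$, and yields
\begin{equation}\label{eq:gap}
\int_E\lambda a\,d\mu\leq0.
\end{equation}

Now parametrize $T$ by $u+s(t''-u)$, with $t''\in[t,t']$ and $0\leq s\leq1$. As
$C$ and $C'$ are closed convex sets containing $u$, the set $E$ meets each ray
in an interval $s_0(t'')<s\leq1$, possibly empty. The integral
in~\eqref{eq:gap} is therefore a positive multiple of the average over $t''$ of
\[
\int_{s_0(t'')}^1s(1-s)\,a\bigl(u+s(t''-u)\bigr)\,ds.
\]
Along each ray, $a$ changes sign once, from negative to positive. Moreover
$\Phi(u,t'')>0$ for $t''\in(t,t')$, by Proposition~\ref{p:long}. So for such
$t''$ the last integral is strictly positive whenever $s_0(t'')<1$.
By~\eqref{eq:gap}, $E$ has measure zero. Being relatively open in $T$, it is
empty.
\end{proof}

\subsection{From null functions to creases}

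\begin{thm}\label{t:null}
Let $\cF$ be a generic functional which is nonnegative on convex functions, and
let $f$ be a null function for $\cF$. Then $f$ has no apex, and $\cF(g)=0$ for
some simple function $g$.
\end{thm}
\begin{proof}
Suppose that $z$ is an apex. By Lemma~\ref{l:positive} its height is at most
zero. Let $H$ be the horizontal line through $z$, and let $B$ be the part of
$\Int$ strictly below $H$, a nonempty convex set.

For $u\in B$ and $t\in\Gamma(u)$, the segment $[u,t]$ crosses $H$ at a point of
its relative interior, and this point cannot be $z$. By
Propositions~\ref{p:nonempty} and~\ref{p:convex}, for fixed $u$ these crossing
points form a nonempty interval. This interval lies either to the left or to
the right of $z$. Thus $B$ is the disjoint union of two sets, and both are
closed in $B$ by (F2) and the continuity of $\Phi$. One of them is therefore
empty. We may assume that all crossing points lie to the left of $z$.

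Choose $m\in H\cap\Int$ to the right of $z$, and a sequence $u_n\in B$
converging to $m$. Let $C_n$ be a contact set containing a long segment from
$u_n$. The interval $C_n\cap H$ contains a point to the left of $z$. Since $z$
is an apex, it contains no point to the right of $z$. By
Lemma~\ref{l:positive}, $C_n$ has a point $t_n\in\bd$ of positive height, and
$[u_n,t_n]$ meets $H$ at $z$ or to its left.

By (F2), a subsequence converges to a flat segment $[m,t]$, with $t\in\bd$,
which contains a point of $H$ at $z$ or to its left. This segment lies in $H$.
As $z\notin\bd$, it has $z$ in its relative interior, a contradiction.

Now let $C$ be any contact set meeting $\Int$. We have shown that all its
extreme points lie on $\bd$, and $C$ does not contain $\Int$ because $f$ is not
affine there. If $C$ has empty interior, it is a chord $\gamma$ of $\Pol$
meeting $\Int$. Otherwise $\partial C$ meets $\Int$ at a point which is not
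extreme in $C$, and the maximal segment of $\partial C$ through this point is
such a chord $\gamma$. In both cases $\gamma\sub C$, and $C$ lies in a closed
half-plane bounded by the line of $\gamma$.

By (F1), no flat segment crosses $\gamma$ transversally, since it would then lie
in $C$. So every contact set lies on one side of $\gamma$, and a simple function
$g$ with crease $\gamma$ is affine on every contact set.
By~\eqref{eq:support}, $\int g\,d\pi_u=g(u)$ for $\nu_0$-almost every $u$.
Integrating over $u$ gives $\cF(g)=0$.
\end{proof}

\section{The crease criterion and extremal metrics}\label{s:main}

\subsection{Reduction to simple functions}

Since $\max(0,\ell)$ and $\max(0,-\ell)$ differ by an affine function, every
simple function agrees with a normalized simple function modulo affine
functions.

\begin{prop}\label{p:semi}
An admissible functional which is nonnegative on simple functions is
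nonnegative on all convex functions.
\end{prop}
\begin{proof}
Suppose that $\cF$ is nonnegative on simple functions, but negative on some
normalized convex function $f$.

Assume first that $\cF$ is generic. By Lemma~\ref{l:ref},
$\cF_\theta=\cF+\theta\cF_0$ is generic for all $\theta\geq0$, and is
nonnegative on convex functions for large $\theta$. Let $\theta_*>0$ be the
least value for which it is nonnegative. Choose $\theta_n<\theta_*$ tending to
$\theta_*$, and normalized convex $f_n$ with $\|f_n\|=1$ and
$\cF_{\theta_n}(f_n)<0$. Then
\[
0\leq\cF_{\theta_*}(f_n)\leq(\theta_*-\theta_n)\cF_0(f_n)\to0.
\]
By Lemma~\ref{l:compact} and Theorem~\ref{t:null}, $\cF_{\theta_*}(g)=0$ for
some simple $g$. But then $\cF(g)=-\theta_*\cF_0(g)<0$, a contradiction.

In general, choose $\eps>0$ so small that the admissible functional
$\cF'=\cF+\eps\cF_0$ still has $\cF'(f)<0$. It satisfies
$\cF'(g)\geq\eps c_0\|g\|$ for all normalized simple $g$. Perturb the data
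$k,w,A$ of $\cF'$ slightly, so that $k>5$ or $k<0$ and $1,w,A$ are linearly
independent. Then restore the vanishing on affine functions by adding a small
affine function to $\beta$. This is possible because the $L^2(\bd)$ pairing is
nondegenerate on affine functions.

We obtain a generic functional $\cF''$. By~\eqref{eq:collar},
$|\cF''(h)-\cF'(h)|\leq\delta\|h\|$ for all convex $h$ normalized at the
original point $z_0$, where $\delta$ is as small as we please. For small
$\delta$, the functional $\cF''$ is nonnegative on simple functions and negative
on $f$. This contradicts the generic case.
\end{proof}

\begin{thm}\label{t:crease}
Let $(\Pol,\Ll)$ be any labelled polygon and $w$ a positive affine function on
$\Pol$. Suppose that $w$ is constant, or that $p\geq4$ or $p\leq-1$. Then
$(\Pol,\Ll,w,p)$ is K-semistable if and only if $\cF_{w,p}(g)\geq0$ for every
simple function $g$. Furthermore, the following are equivalent.
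\begin{enumerate}
\item[(i)] $\cF_{w,p}(g)>0$ for every simple function $g$.
\item[(ii)] $(\Pol,\Ll,w,p)$ is K-polystable.
\item[(iii)] $(\Pol,\Ll,w,p)$ is uniformly K-stable.
\end{enumerate}
\end{thm}
\begin{proof}
The functional $\cF=\cF_{w,p}$ is admissible, so the first statement is
Proposition~\ref{p:semi}. The implications
(iii)$\Rightarrow$(ii)$\Rightarrow$(i) are immediate.

Assume (i). We first show that $\cF(g)/\|g\|$ has a positive lower bound on
normalized simple functions. Take a minimizing sequence $g_n=\max(0,\ell_n)$,
with $|d\ell_n|=1$ and $\ell_n(z_0)\leq0$. We may assume that $\ell_n\to\ell$.
If $\ell$ vanishes somewhere in $\Int$, then $g=\max(0,\ell)$ is simple and the
ratios converge to $\cF(g)/\|g\|>0$. Otherwise $\ell<0$ on $\Int$, so for each
$r<1$ the function $g_n$ vanishes on $\Pol_r$ for large $n$. Then
\eqref{eq:collar} gives $\liminf\cF(g_n)/\|g_n\|\geq\inf\beta>0$.

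It follows that for small $\eps>0$, the functional $\cF-\eps\cF_0$ is admissible
and nonnegative on simple functions. By Proposition~\ref{p:semi} and
Lemma~\ref{l:ref},
\[
\cF(f)\geq\eps\cF_0(f)\geq\eps c_0\|f\|
\]
for every normalized convex $f$. This is (iii).
\end{proof}

\begin{rem}
Negativity on a simple function persists under small changes of the crease.
Hence a polarized toric surface for which $\cF_{1,p}$ is negative on some convex
function is destabilized by a rational simple function, that is, by a toric
test configuration whose central fibre has two components. By contrast, the
crease produced by Theorem~\ref{t:null} need not be rational, and we make no
claim that positivity on rational creases alone implies (i).
\end{rem}

\subsection{Existence of weighted extremal metrics}

We use the following known result: \emph{if the Delzant polytope of a smooth
compact toric manifold is uniformly K-stable with respect to $(w,p)$, then the
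manifold admits a compatible toric $(w,p)$-extremal metric.} For $w$ constant
this follows from the work of Chen--Cheng and He~\cite{CC,He};
see~\cite{LLS}. In general, $(w,p)$-extremal metrics are the weighted extremal
metrics of Lahdili~\cite{Lahdili} for the pair of weights
$(w^{1-p},w^{-1-p})$. Uniform K-stability implies that the relative weighted
Mabuchi functional is coercive modulo the complex torus~\cite[\S7]{Jubert}.
Coercivity implies existence, for any pair of smooth positive weights, by a
theorem of Jubert and Pan~\cite[Theorem~B]{JP}.

\begin{thm}\label{t:existence}
Let $(M,\omega)$ be a smooth compact toric surface with Delzant polygon
$(\Pol,\Ll)$, and let $w$ and $p$ be as in Theorem~\textup{\ref{t:crease}}. Then
the following are equivalent.
\begin{enumerate}
\item[(i)] $(M,\omega)$ admits a compatible toric $(w,p)$-extremal metric.
\item[(ii)] $(\Pol,\Ll,w,p)$ is K-polystable.
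\item[(iii)] $\cF_{w,p}(g)>0$ for every simple function $g$.
\end{enumerate}
In particular, a toric surface admits an extremal K\"ahler metric in a given
K\"ahler class if and only if the relative Donaldson--Futaki functional of that
class is positive on simple functions.
\end{thm}
\begin{proof}
By Theorem~\ref{t:crease}, (ii) and (iii) are equivalent and imply uniform
K-stability. They therefore imply (i), by the result just quoted.

Conversely, given (i), substitute $A=s_{J,w,p}$ from~\eqref{eq:scal}
into~\eqref{eq:F} and integrate by parts on each side of the crease $\gamma$ of
$g=\max(0,\ell)$. As in~\cite{ACG,AM}, the boundary conditions on $\bH$ cancel
the integral over $\bd$, leaving
\[
\cF_{w,p}(g)=\int_\gamma w^{1-p}\,\bH(d\ell,d\ell)\,\frac{d\tau}{|d\ell|},
\]
where $d\tau$ now denotes arc length on $\gamma$. This is positive because
$\bH$ is positive definite on $\Int$.

For the last statement, take $w=1$. By Calabi's theorem on the symmetries of
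extremal metrics, any extremal metric is carried to a toric one by an
automorphism.
\end{proof}

\begin{rem}
The value $p=4=m+2$ is the one which arises in the Levi--K\"ahler construction
of~\cite{ACGL}. For an integral class, $(w,4)$-extremal metrics correspond to
extremal Sasaki structures on the associated circle bundle, with Reeb field
determined by $w$~\cite{AC}. Theorem~\ref{t:existence} thus decides which Reeb
fields on these toric $5$-manifolds are extremal.
\end{rem}

\subsection{A polynomial criterion}

We finish by making the unweighted criterion explicit. Polynomials of the
following kind appear, for quadrilaterals, in~\cite{ACG,Sektnan}.

Let $z_1,\ldots,z_n$ be the vertices of $\Pol$ in anticlockwise order, and put
$z_{n+1}=z_1$. For $i<j$ and $(s,s')\in[0,1]^2$, let
\[
u=z_i+s(z_{i+1}-z_i),\qquad u'=z_j+s'(z_{j+1}-z_j),
\]
and define
\[
P_{ij}(s,s')=\cF_{1,p}\bigl(\max(0,\ell)\bigr),\qquad
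\ell(z)=\det(z-u,\,u'-u).
\]

\begin{cor}\label{c:poly}
Each $P_{ij}$ is a polynomial of degree at most three in each variable. A smooth
toric surface admits an extremal metric in the K\"ahler class of $\Pol$ if and
only if $P_{ij}(s,s')>0$ for all $i<j$ and all $(s,s')\in[0,1]^2$ such that
$[u,u']$ meets $\Int$.

Consequently, the K\"ahler classes containing extremal metrics form a
semialgebraic subset of $H^2(M,\R)$, and there is an algorithm which decides
whether a given class with algebraic coordinates belongs to it.
\end{cor}
\begin{proof}
The function $\max(0,\ell)$ is supported on the polygon with vertices
$u,z_{i+1},\ldots,z_j,u'$, on which it equals $\ell$. Triangulate this polygon
from $u$. The following quantities are affine in $s$ and in $s'$ separately: the
areas of the triangles, the $\sigma$-lengths of their sides on $\bd$, and the
values of $A$ and $\ell$ at their vertices. (Note that $\ell(u)=\ell(u')=0$.)
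The integral of $A\ell$ over a triangle is its area times a bilinear expression
in these values. This gives the bound on the degree.

Up to a positive factor and the addition of an affine function, every simple
function arises in this way. So the criterion follows from
Theorem~\ref{t:existence}.

For a fixed fan, the vertices and the $\sigma$-lengths of the edges depend
linearly on the support numbers of $\Pol$. The coefficients of $A$, and hence
those of $P_{ij}$, are rational functions of the support numbers with rational
coefficients. The remaining statements follow from the Tarski--Seidenberg
theorem.
\end{proof}

\begin{rem}
The sign-changing case is not exotic. For the lattice triangle with vertices
$(0,0)$, $(N,0)$ and $(0,1)$, the value of $A$ at $(0,1)$ is a positive multiple
of $2-N$. Truncating this vertex slightly gives the Hirzebruch surface of degree
$N$, and further small corner cuts give smooth toric surfaces of arbitrarily
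large Picard number. For $N\geq3$, the function $A$ changes sign on all of
these polygons, by continuity.
\end{rem}

\begin{rem}
The restriction on $p$ enters only through Lemma~\ref{l:kappa}. For $-1<p<4$ we
have $\kappa''(1)=(p+1)(p-4)/25<0$, so Proposition~\ref{p:long} fails. We do not
know whether Theorem~\ref{t:crease} remains true for nonconstant $w$ in this
range.
\end{rem}

\end{document}
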